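\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,mathtools}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\def\la{\langle}
\def\ra{\rangle}
\def\bbE{{\mathbb E}}
\def\bbP{{\mathbb P}}
\def\bbQ{{\mathbb Q}}
\def\cB{{\mathcal B}}
\def\cD{{\mathcal D}}
\def\cE{{\mathcal E}}
\def\cG{{\mathcal G}}
\def\cL{{\mathcal L}}
\def\cS{{\mathcal S}}
\def\cT{{\mathcal T}}
\def\sA{{\mathsf A}}
\def\sm{{\mathsf m}}
\def\op{{\mathsf{op}}}
\def\TV{{\mathsf{TV}}}
\def\KL{{\mathsf{KL}}}
\def\err{{\mathsf{err}}}
\def\eps{\varepsilon}
\DeclareMathOperator{\sech}{sech}

\title{Mixing of the Ising $p$-Spin Model from Random Initializations}
\author{Claude}
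\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that Glauber dynamics for the Ising $p$-spin glass, started from a uniformly random configuration, needs exponential time to mix when $p$ is large and $(1+\eps)\beta_d\le\beta\le c\sqrt p/\log p$.
Here $\beta_d$ is the dynamical threshold predicted in physics.
Earlier exponential lower bounds for this model started the chain inside a bottleneck.
In the other direction, for every $p\ge3$ and every $\beta<\beta_d$, we prove that the chain mixes in $\Theta(N\log N)$ updates from a typical configuration of the Gibbs measure.
This includes temperatures at which the worst-case mixing time is exponential.
\end{abstract}

\maketitle

\section{Model and notions of random initialization}

Fix $p\ge3$, and let $G=(g_S)$ be IID standard Gaussians indexed by the $p$-element subsets of $[N]$.
The Ising $p$-spin Hamiltonian and its Gibbs measure at inverse temperature $\beta>0$ are
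\[
H_N(x)=\sqrt{\frac{p!}{N^{p-1}}}\sum_{|S|=p}g_S\prod_{i\in S}x_i,
\qquad
\mu_\beta(x)=\frac{e^{\beta H_N(x)}}{Z},
\qquad x\in\Sigma_N=\{\pm1\}^N.
\]
Glauber dynamics $(X_t)_{t\ge0}$ resamples each spin at rate one from its conditional law under $\mu_\beta$, so one unit of time is about $N$ updates.
Its transition kernel is denoted $P_t$.
Since \cite{KT87}, these dynamics have been predicted to freeze at
\begin{equation}\label{eq:betad}
\beta_d=\sup\big\{\beta:\ \sm(p\beta^2q^{p-1})<q\text{ for all }q\in(0,1]\big\},
\qquad
\sm(\lambda)=\bbE\tanh(\lambda+\sqrt\lambda\,\zeta),
\end{equation}
where $\zeta$ is standard Gaussian.
One has $\beta_d=(1+o_p(1))\sqrt{2\log p/p}$ as $p\to\infty$ \cite{FLPR12,EMS25}, while the static transition tends to $\sqrt{2\log2}$.

This prediction is not about the worst initial condition.
Worst-case mixing is rapid for $\beta\le c(p^3\log p)^{-1/2}$ \cite{ABXY24,AJKPV24}, but Kouraich and Warzel \cite{KW26} showed that for large $p$ it is exponentially slow once $\beta>C\log p/p$, far below $\beta_d$.
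Their work followed that of Sellke \cite{Sel25} on the Sherrington--Kirkpatrick (SK) model $p=2$.
Sellke found that rare traps make low temperature mixing slower than predicted, and proposed reading such predictions as statements about a uniform or Gibbs-distributed initialization.
For the SK model, the recent preprints \cite{OAI26} give stretched exponential upper and lower bounds from a Gibbs sample at low temperature.
For $p\ge3$, proving fast mixing from a random initialization below $\beta_d$, and slow mixing above it, is stated as an open problem in \cite{KW26}.

Our first result gives slow mixing from a uniform initialization, with the predicted threshold to leading order in $p$.

\begin{theorem}\label{thm:slow}
There is an absolute constant $c_0>0$ such that the following holds. Let $\eps>0$, $p\ge p_0(\eps)$, and
\[
(1+\eps)\sqrt{\frac{2\log p}{p}}\le\beta\le\frac{c_0\sqrt p}{\log p}.
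\]
Then there are $c>0$ and sets $\cT=\cT(G)\subseteq\Sigma_N$ such that for large $N$ and any $X_0$ independent of $G$,
\[
\bbE\mu_\beta(\cT)\ge1-e^{-cN},
\qquad
\bbP\big[X_t\in\cT\text{ for some }t\le e^{cN}\big]\le e^{-cN}.
\]
\end{theorem}

Thus the total variation distance to equilibrium stays exponentially close to $1$ for an exponentially long time.
The range of $\beta$ extends far past the static transition.
For large $p$, the Gibbs measure is known to shatter into small clusters between $(1+\eps)\beta_d$ and $(1-\eps)\sqrt{2\log2}$ \cite{GJK25,ElA26}.
Shattering traps a chain that starts in a cluster, and it rules out stable sampling algorithms.
It does not prevent a chain that starts outside the clusters from falling into each with the correct probability, and Glauber dynamics is not known to be stable on long time scales.

Our second result concerns a Gibbs-distributed initial state which is then held fixed.
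It applies to every $p\ge3$, up to the exact threshold \eqref{eq:betad}.

\begin{theorem}\label{thm:fast}
Let $p\ge3$ and $0<\beta<\beta_d$. There are $c,C>0$ such that for large $N$,
\[
\bbE\sum_{x\in\Sigma_N}\mu_\beta(x)\,\|P_t(x,\cdot)-\mu_\beta\|_{\TV}
\quad\text{is}\quad
\begin{cases}
\text{at most }N^{-c}&\text{if }t\ge C\log N,\\
\text{at least }1-N^{-c}&\text{if }t\le c\log N.
\end{cases}
\]
\end{theorem}

The closest earlier results are the sampling algorithm of \cite{EMS25} and, for spherical models, the weak Poincar\'e inequalities of \cite{HMRW25}.
They rely on stochastic localization, which breaks down at a threshold below $\beta_d$; see the discussion in \cite{DHMR26}.
We instead condition on the two ends of a trajectory and apply the Gaussian log-Sobolev inequality to the disorder.
This turns decay of the autocorrelation function into decay of the mutual information between $X_0$ and $X_t$.

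We use the following notation and facts in both proofs.
Let $R(x,y)=\la x,y\ra/N$. For fixed $k$, Newton's identities show that
\begin{equation}\label{eq:cov}
\frac{k!}{N^k}\sum_{|S|=k}\prod_{i\in S}x_iy_i
\quad\text{is both}\quad
R^k+O(1/N)\quad\text{and}\quad O(|R|^k+N^{-k/2}).
\end{equation}
Let $x^i$ be $x$ with spin $i$ flipped, $\partial_if(x)=x_i(f(x)-f(x^i))/2$, and $\nabla f=(\partial_if)_{i\le N}$.
Call $G$ \textbf{regular} if $\|(\partial_i\partial_jH_N(x))_{ij}\|_{\op}\le C_p$ for every $x$, with $C_p$ a large constant.
This has probability $1-e^{-cN}$ by a net argument, since the quadratic form at a fixed unit vector has variance $O(1/N)$.
By homogeneity, regularity implies $|\nabla H_N|^2=O(N)$ everywhere.
Finally, the \textbf{gauge symmetry} $x_i\mapsto s_ix_i$, $g_S\mapsto g_S\prod_{i\in S}s_i$, for $s\in\Sigma_N$, makes all deterministic initial states equivalent.

\section{Proof of Theorem~\ref{thm:slow}}

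The sets $\cT$ below respect the gauge symmetry, so we may take $X_0$ uniform.
It suffices to study $e^{cN}$ steps of the chain $(Y_k)$ observed at update times, whose kernel we call $K$. Rescale by
\[
\kappa=\sqrt{\log p/p},\qquad \beta=b\kappa,\qquad E(x)=\frac{H_N(x)}{\kappa N},\qquad n=\kappa^2N.
\]
Then $\beta H_N=nbE$, each $E(x)$ has variance $(1-o(1))/n\le1/n$, and the predicted threshold is $b=\sqrt2$.
We always send $N\to\infty$ with $p$ fixed.
For regular $G$, one step changes $E$ by $o(1)$.

The measure $e^{nbE}$ is invariant, so domination by a multiple of it is preserved in time. Hence for $\eta>0$ and all $k$,
\begin{equation}\label{eq:max}
\bbP\big[Y_k=x,\ |E(Y_0)|\le\eta\ \big|\ G\big]\le2^{-N}e^{nb(E(x)+\eta)},
\end{equation}
and $|E(Y_0)|\le\eta$ has probability $1-e^{-cN}$.
This bound is useless on typical Gibbs configurations.
The idea is to apply it to the configurations of lower energy which must be crossed on the way there.
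This is in the spirit of the gateways of Jerrum \cite{Jer92}, and of their use for a prescribed initial state in \cite{CMZ23}.
For large $b$, \eqref{eq:max} suffices. To reach $b=\sqrt2$ we will have to improve it.

\begin{lemma}\label{lem:static}
Let $\beta\le1/2$. If a random set $\mathcal A$ satisfies $\bbE\sum_{x\in\mathcal A}e^{\beta H_N(x)}\le e^{-cN}\bbE Z$, then $\bbE\mu_\beta(\mathcal A)\le e^{-c'N}$.
Moreover, for every $\beta>0$ and $a<\min(\beta,1/2)$, we have $\bbE\mu_\beta(H_N\le aN)\le e^{-cN}$.
\end{lemma}

\begin{proof}
For $\beta\le1/2$, \eqref{eq:cov} gives $\bbE Z^2/(\bbE Z)^2\le C\,\bbE e^{NR^2/4}\le C\sqrt2$, where $R$ is the overlap of two uniform points.
By the Paley--Zygmund inequality and Gaussian concentration, $Z\ge e^{-cN/2}\bbE Z$ with exponentially high probability.
This gives the first claim, and with it the second claim for $\beta\le1/2$.
Finally, $\mu_\beta(H_N\le aN)$ is nonincreasing in $\beta$.
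\end{proof}

\subsection{An energy ceiling}

The next lemma uses a first moment bound on tuples of separated points, as in \cite{GJK25}.

\begin{lemma}\label{lem:ceiling}
There is an absolute constant $C_0$ such that the following holds.
If $b\ge1$, $C_0\le A\le1/(4\kappa)$ and $A^2\ge C_0b\sqrt{\log A}$, then with probability $1-e^{-cN}$ we have $E(Y_k)<A$ for all $k\le e^{cN}$.
\end{lemma}

\begin{proof}
Set $u=2\log A$, $d=\lceil uN/2p\rceil$, $m=\lceil A^2\rceil$ and $E_0=4\sqrt u$.
A Hamming ball of radius $d$ has at most $(eN/d)^d\le e^{un}$ points, and $md\le N/2$.
By \eqref{eq:cov}, energies at distance between $d$ and $N/2$ have correlation at most $A^{-2}+o(1)$.
So for $j\le m$ points at such mutual distances, the sum of their energies has variance at most $4j/n$.
They all have energy at least $E_0$ with probability at most $e^{-njE_0^2/8}=e^{-2jun}$.

Call $x_1$ an \emph{entrance} if there are points $x_1,\dots,x_j$ of energy at least $E_0$, with $j\le m$, consecutive distances $d$ and mutual distances at least $d$, such that either $j=m$ or some point within distance $d$ of $x_j$ has energy at least $A$.
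By a union bound and Cauchy--Schwarz, a fixed point is an entrance with probability at most
\[
e^{mun}e^{-2mun}+\sum_{j\le m}e^{jun}\big(e^{-2jun}e^{-nA^2/2}\big)^{1/2}\le(m+1)e^{-nA^2/4}.
\]
Suppose $G$ is regular, $|E(Y_0)|\le1$, and the chain reaches a point $y$ with $E(y)\ge A$. Stop it there.
Let $x_1$ be the point following its last visit to $\{E<E_0\}$.
As long as $y$ is farther than $d$ from $x_j$, let $x_{j+1}$ be the last point of the path at distance $d$ from $x_j$.
This exhibits $x_1$ as an entrance of energy at most $E_0+1$.
By \eqref{eq:max} with $\eta=1$, such a point is visited at a given step with probability at most $(m+1)e^{n(b(E_0+2)-A^2/4)}\le e^{-n}$.
\end{proof}

\subsection{An improved density bound}

Fix $b_0$ and $\eta\in(0,1/10)$, assume $\sqrt2+3\eta\le b\le b_0$, and take $p$ large depending on $(b_0,\eta)$.
Below energy $E_1=\sqrt2-\eta$, so many spins are free to flip that the energy has a predictable drift, even on the rare sets which \eqref{eq:max} allows the chain to visit.
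To express this, define
\[
U(x)=\exp\Big(n\big[\tfrac12E(x)^2-(b-3\eta)E(x)\big]\Big),
\qquad
\cB=\{x:\ -2\eta\le E(x)\le E_1,\ KU(x)>U(x)\}.
\]

\begin{lemma}\label{lem:drift}
For each $x$, we have $\bbP[x\in\cB,\ G\text{ regular}]\le e^{-3b_0n}$.
\end{lemma}

\begin{proof}
Condition on $E=E(x)\in[-2\eta,E_1]$.
Put $\Delta_i=H_N(x^i)-H_N(x)$ and $\theta=\kappa(b-3\eta-E)\in[\eta\kappa,\beta]$.
Then $U(x^i)/U(x)=e^{-\theta\Delta_i+\Delta_i^2/2N}$.
Since $\sum_i\Delta_i^2=O(N)$ for regular $G$,
\begin{equation}\label{eq:drift}
N\Big(\frac{KU(x)}{U(x)}-1\Big)=\sum_iF(\Delta_i)+O(1),
\qquad
F(\Delta)=\frac{e^{-\theta\Delta}-1}{1+e^{-\beta\Delta}}.
\end{equation}
The $\Delta_i$ are exchangeable Gaussians with sum $-2pH_N(x)$. Their conditional law is therefore that of
\[
\Delta_i=-2(p\kappa a+\sigma\zeta_i),\qquad a=E-\frac{\sigma}{p\kappa N}\sum_j\zeta_j,
\]
with $\zeta_i$ IID standard Gaussian and $\sigma^2=p-O(1/N)\le p$.
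We have $|a-E|\le\eta/2$ except with probability $2e^{-\eta^2pn/8}$.

Consider first a deterministic $a$ with $|a-E|\le\eta/2$, so that $\theta'=\beta-\theta-\kappa a\ge\eta\kappa$.
As $N\to\infty$, the density of $\Delta_i$ tends to
\[
\varphi(\Delta)=(8\pi p)^{-1/2}\,p^{-a^2/2}\,e^{-\kappa a\Delta/2-\Delta^2/8p}.
\]
Pairing $\Delta$ with $-\Delta$, and then keeping only $\Delta\in[1/\kappa,2/\kappa]$, gives
\[
\int F\varphi=-\int_0^\infty\frac{(1-e^{-\theta\Delta})(1-e^{-\theta'\Delta})}{1+e^{-\beta\Delta}}\varphi(\Delta)\,d\Delta
\le-\frac{c_\eta\,p^{-a^2/2}}{\sqrt{\log p}}.
\]
Also $|F(\Delta)|\le\min(1,e^{(\beta-\theta)\Delta})\le e^{\kappa a_+\Delta/2}$, so $\int F^2\varphi\le\int|F|\varphi\le p^{-a_+^2/2}$.
Recall that $-3\eta\le a\le\sqrt2-\eta/2$.
By Bernstein's inequality, $\sum_iF(\Delta_i)\le\frac N2\int F\varphi$ except with probability
\[
\exp\big(-c'_\eta Np^{-a^2+a_+^2/2}/\log p\big)\le\exp(-Np^{-1+\eta/2}).
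\]
Since $F$ is Lipschitz, a union bound over a grid of mesh $1/N$ covers the random value of $a$.
Then \eqref{eq:drift} is negative.
For large $p$, the exceptional probabilities sum to at most $e^{-3b_0n}$.
\end{proof}

Let $\cG_k$ be the event that $G$ is regular, $|E(Y_0)|\le\eta$, and $Y_0,\dots,Y_k$ avoid $\cB\cup\{E<-2\eta\}$.
By \eqref{eq:max} and Lemma~\ref{lem:drift},
\begin{equation}\label{eq:good}
\bbP[\cG_k^c]\le e^{-cN}+(k+1)\big(e^{-nb\eta}+e^{\sqrt2bn-3b_0n}\big).
\end{equation}

\begin{lemma}\label{lem:density}
With $C=C(b_0)$, for all $x$ and $k$,
\[
\bbP[Y_k=x,\ \cG_k\mid G]\le(k+1)\,2^{-N}\exp\Big(n\big[1+b(E(x)-\sqrt2)_++C\eta\big]\Big).
\]
\end{lemma}

\begin{proof}
We may assume $G$ is regular and $E(x)\ge-2\eta$.
By reversibility, the left side is at most $2^{-N}e^{nb(E(x)+\eta)}$ times the probability that the chain started at $x$ avoids $\cB\cup\{E<-2\eta\}$ for $k$ steps and ends in $\{|E|\le\eta\}$.
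Decompose this event according to the first step $j\le k$ from which the energy stays at most $E_1$.
The energy at step $j$ lies in $[E'-o(1),E_1]$, where $E'=\min(E(x),E_1)$, and $U$ is decreasing in the energy on this range.
From step $j$ on, the path stays in the region where $KU\le U$, and it ends where $U\ge e^{-nb\eta}$.
By the supermartingale inequality, each $j$ contributes at most $\exp(n[E'^2/2-bE'+C\eta])$.
Now use $E'^2/2\le1$ and $E(x)-E'\le(E(x)-\sqrt2)_++\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:slow}]
Let $b_0$ be a large absolute constant.
If $b\ge b_0$, take $A=\frac12\min(b,1/2\kappa)$ and $\cT=\{E\ge A\}$.
Lemma~\ref{lem:ceiling} applies because $\beta\le c_0\sqrt p/\log p$, and Lemma~\ref{lem:static} bounds the Gibbs mass of $\cT^c$.

Now let $(1+\eps)\sqrt2\le b\le b_0$.
Take $\eta$ small depending on $\eps$, and then $p$ large. Constants in $O(\eta)$ depend only on $\eps$.
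As in \cite{ElA26,KW26}, we surround each typical point by a Hamming sphere. Its radius is chosen so that the mean energy on the sphere is $\sqrt2$. Set
\[
s=b^2/2>1,\qquad u=\tfrac12\log s,\qquad V=1-1/s,\qquad d=\lfloor uN/2p\rfloor.
\]
The sphere $S_d(y)$, and the ball it bounds, have at most $e^{n(u/2+o_p(1))}$ points.
For $z\in S_d(y)$, write $E(z)=\varrho E(y)+w(y,z)$ with $w(y,\cdot)$ independent of $E(y)$.
Here $\varrho=\sqrt2/b+o_p(1)$, and $w(y,z)$ has variance $(V+o_p(1))/n$. Define
\[
\cT=\Big\{y:\ |E(y)-b|\le\eta,\ \max_{z\in S_d(y)}w(y,z)\le\sqrt{uV}+\eta\Big\}.
\]
Tilting the disorder by $e^{\beta H_N(y)}$ moves the mean of $E(y)$ to $b+o(1)$ and leaves $w(y,\cdot)$ unchanged.
So a union bound over $z$ and Lemma~\ref{lem:static} give $\bbE\mu_\beta(\cT)\ge1-e^{-cN}$.

The chain starts within distance $d$ of $\cT$ with probability at most $e^{n(-s+u/2+O(\eta))}\le e^{-cN}$.
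Otherwise, to reach $y\in\cT$ it must visit some $z\in S_d(y)$, and there $E(z)-\sqrt2=w(y,z)+O(\eta)$.
By Lemma~\ref{lem:density}, the probability that $\cG_k$ holds and such a visit occurs at step $k$ is at most
\[
(k+1)\,e^{n(1-s+u/2+O(\eta))}\ \bbE\big[e^{nbw_+};\ w\le\sqrt{uV}+\eta\big].
\]
The function $bw_+-w^2/2V$ increases up to $w=bV\ge\sqrt{uV}$, so the expectation is at most $e^{n(b\sqrt{uV}-u/2+O(\eta))}$.
The whole expression is therefore at most
\[
(k+1)\exp\Big(n\big[-(s-1)+\sqrt{(s-1)\log s}+O(\eta)\big]\Big).
\]
Since $\log s<s-1$, the exponent is negative for small $\eta$.
Summing over $k\le e^{cN}$ and using \eqref{eq:good} finishes the proof.
\end{proof}

\begin{remark}
For fixed $\beta$ and large $p$, Lemma~\ref{lem:ceiling} says more.
For an exponentially long time, $H_N(X_t)/N$ stays below $Cp^{-1/4}\sqrt{\beta\log p}$, which is a vanishing fraction of the equilibrium energy as $p\to\infty$.
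\end{remark}

\section{Proof of Theorem~\ref{thm:fast}}

Fix $\beta<\bar\beta<\beta_d$. Constants may now depend on $p,\beta,\bar\beta$.
Write $\mu=\mu_\beta$, $H(x)=\beta H_N(x)=\la G,\phi(x)\ra$ and $h_i=\partial_iH$.
By \eqref{eq:cov},
\begin{equation}\label{eq:phi}
|\la\phi(x),\phi(y)\ra|\le C\big(N|R(x,y)|^3+N^{-1/2}\big).
\end{equation}
Also $|\nabla H(x)|\le C|G|$ by Cauchy--Schwarz.
Let $\sA_i$ be conditional expectation under $\mu$ given all spins but $i$. The generator and Dirichlet form are
\[
\cL=\sum_i(\sA_i-1)=\sum_i(\tanh h_i-x_i)\partial_i,
\qquad
\cE(f)=\sum_{\text{edges }\{x,x'\}}\frac{\mu(x)\mu(x')}{\mu(x)+\mu(x')}\big(f(x)-f(x')\big)^2.
\]

We use three standard facts about a Gaussian measure $\gamma$ with identity covariance \cite{BGL14}.
The log-Sobolev inequality states that $\KL(\nu|\gamma)\le\frac12\nu(|\nabla\log\frac{d\nu}{d\gamma}|^2)$.
The transport inequality states that $|\nu(F)-\gamma(F)|\le\sqrt{2\KL(\nu|\gamma)}$ for every $1$-Lipschitz map $F$ into a Euclidean space.
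Hypercontractivity states that the noise operator with correlation $1/\sqrt3$ is a contraction from $L^2(\gamma)$ to $L^4(\gamma)$.

Until the last paragraph of the proof, $\bbP$ and $\bbE$ refer to the \textbf{planted model} \cite{AC08}, in which $X_0$ is uniform and $G-\phi(X_0)$ is an independent standard Gaussian vector.
Then $G$ has density $\hat Z=2^{-N}\sum_xe^{H(x)-|\phi(x)|^2/2}$ with respect to the standard Gaussian measure $\gamma$, and $X_0\sim\mu$ given $G$.
Regularity still has probability $1-e^{-cN}$, since the norms defining it are $O(N^{-1/2})$-Lipschitz in $G$.
Note that $\bbE[1/\hat Z]=1$, and that by the log-Sobolev inequality,
\begin{equation}\label{eq:contig}
\bbE\log\hat Z\le\tfrac12\bbE|\mu(\phi)|^2\le C\big(N\,\bbE\mu^{\otimes2}(|R|^3)+N^{-1/2}\big).
\end{equation}
The objects of study are the heat kernel, autocorrelation and mutual information
\[
k_t(x,y)=\frac{P_t(x,y)}{\mu(y)},\qquad r(t)=\bbE R(X_0,X_t),\qquad I(t)=\frac1N\bbE\log k_t(X_0,X_t).
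\]
The function $I$ is nonincreasing with $0\le I\le\log2$.
By the spectral theorem, $r$ is nonincreasing and $1$-Lipschitz, $r(t)\ge e^{-t}$, and $\bbE\mu^{\otimes2}(R^2)\le\bbE R(X_0,X_t)^2$.
Our goal is to show $NI(C\log N)\le N^{-c}$.

A quantity is \textbf{negligible} if it is $O(N^{-j})$ for every $j$, uniformly in the time parameters.
An event holds \textbf{with overwhelming probability} (w.o.p.) if its complement has negligible probability.

\subsection{Concentration at short times}

\begin{lemma}\label{lem:conc}
There is $c_1>0$ such that the following holds with $t_1=c_1\log N$, uniformly over inverse temperatures at most $\bar\beta$.
For $t\le t_1$, w.o.p.\ $|R(X_0,X_t)-r(t)|\le N^{-1/4}$. For every $t\ge0$, w.o.p.
\[
\log k_t(X_0,X_t)\le N\delta(t),\qquad\text{where}\quad\delta(t)\coloneqq I(t\wedge t_1)+N^{-1/5}.
\]
\end{lemma}

\begin{proof}
We start with a Bakry--\'Emery gradient estimate for regular $G$.
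Let $J_{ij}=\partial_i\partial_jH$ and $M_{ij}=\partial_i\tanh h_j=\sech^2(h_j)(J_{ij}+O(J_{ij}^2))$.
The flip rate of spin $j$ is $c_j=(1-x_j\tanh h_j)/2\ge\sech^2(h_j)/4$.
Regularity thus gives $\|M\|_{\op}\le C$ and $\sum_jM_{ij}^2/c_j\le C$.
For $u=P_tf$, the discrete product rule gives
\[
\partial_i\cL u-\cL\partial_iu=-\partial_iu+\sum_jM_{ij}\partial_ju-2x_i\sum_jM_{ij}\partial_i\partial_ju.
\]
Hence, by Cauchy--Schwarz,
\[
(\partial_t-\cL)|\nabla u|^2=2\sum_i\partial_iu\,(\partial_i\cL u-\cL\partial_iu)-4\sum_{i,j}c_j(\partial_i\partial_ju)^2\le C|\nabla u|^2.
\]
By the maximum principle, we can choose $c_1$ so that $|\nabla f|\le1$ implies $|\nabla P_tf|\le N^{1/40}$ for $t\le t_1$.
For such $f$ and $t$, regular $G$ and arbitrary $G'$, we obtain
\begin{equation}\label{eq:lip}
\bbP_x\big[|f(X_t)-P_tf(x)|\ge N^{1/20}\,\big|\,G\big]\le2e^{-cN^{1/40}},
\qquad
|P_t^Gf-P_t^{G'}f|\le N^{1/20}|G-G'|.
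\end{equation}
The first bound is Freedman's inequality for the martingale $P_{t-s}f(X_s)$, whose jumps are at most $2N^{1/40}$ and whose predictable quadratic variation is at most $4t_1N^{1/20}$.
The second follows from Duhamel's formula and $|(\cL^G-\cL^{G'})u|\le C|G-G'||\nabla u|$.

Condition on $X_0=x$; by gauge symmetry the choice of $x$ does not matter.
By Gaussian isoperimetry, $G$ is w.o.p.\ within distance $N^{1/20}$ of any given set of probability at least $\alpha=e^{-N^{1/50}}$.
Together with \eqref{eq:lip} for $f=\la x,\cdot\ra/\sqrt N$, this shows that $R(X_0,X_t)$ is w.o.p.\ within $2N^{-2/5}$ of a constant, proving the first claim.

For the second claim we use a blowing-up argument \cite{Mar86}.
Let $t\le t_1$, let $S$ be the expected entropy of $P_t(x,\cdot)$, and let $B_G=\{y:P_t^G(x,y)\ge e^{-S+N^{2/3}}\}$.
Suppose $\bbP[X_t\in B_G]\ge3\alpha$.
Then the set $\cD$ of regular $G$ with $P_t^G(x,B_G)\ge\alpha$ has probability at least $\alpha$.
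Apply \eqref{eq:lip} to the Hamming distance from $B_G$ divided by $\sqrt N$.
If $G'$ is regular and within $N^{1/20}$ of some $G\in\cD$, it follows that $P_t^{G'}(x,\cdot)$ puts all but negligible mass within distance $3N^{3/5}$ of $B_G$.
Its entropy is then at most $S-N^{2/3}+O(N^{3/5}\log N)$.
This holds w.o.p.\ in $G'$, contradicting the definition of $S$.
So w.o.p.\ $\log P_t(X_0,X_t)\le-S+N^{2/3}$.
The variables $\log Z$ and $H(X_t)\overset d=H(X_0)$ concentrate at scale $\sqrt N$. Hence w.o.p.\ $\log k_t(X_0,X_t)\le NI(t)+2N^{2/3}$.

Finally, $\mu^{\otimes2}((k_t-L)_+)$ is nonincreasing in $t$ for each $L>0$, by convexity.
So for $t\ge t_1$ we have $\bbP[k_t(X_0,X_t)>2L]\le2\,\bbP[k_{t_1}(X_0,X_{t_1})>L]$, which covers the remaining times.
\end{proof}

\subsection{Decay of the autocorrelation}

The definition of $\beta_d$ enters only through the next lemma, which we prove by a dynamical form of the cavity method.

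\begin{lemma}\label{lem:auto}
At every inverse temperature at most $\bar\beta$, we have $\limsup_N\int_0^sr(t)\,dt\le C$ for all $s>0$.
\end{lemma}

\begin{proof}
Write $x=(z,\sigma)\in\Sigma_{N-1}\times\{\pm1\}$ and $H(x)=H^\circ(z)+\sigma h(z)$, where $h(z)=\la g,\psi(z)\ra$ and $g$ collects the couplings involving site $N$.
Then $H^\circ$ is a $p$-spin Hamiltonian on $N-1$ sites with a slightly smaller inverse temperature. We mark its associated objects by $\circ$.
By \eqref{eq:cov}, $\la\psi(z),\psi(z')\ra=p\beta^2R(z,z')^{p-1}+O(1/N)$. Put $v=|\psi|^2$.

Under $\bbE_0$, let $(G^\circ,z)$ be planted, $g$ standard Gaussian and $\sigma$ uniform, all independent.
The planted law of $(G,x)$ has density $u=e^{\sigma h(z)-v/2}$ with respect to this law.
Let $w=e^{\sqrt3\sigma h(z)-3v/2}-1$. Integrating out $g$ and using Lemma~\ref{lem:conc}, for fixed $s$,
\[
B(s)\coloneqq\int_0^s\bbE_0[wP_t^\circ w]\,dt
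=\int_0^s\bbE\big[e^{3\la\psi(X_0^\circ),\psi(X_t^\circ)\ra}-1\big]dt
\le C\int_0^sr^\circ(t)^2dt+o(1).
\]
Let $\cE^-\le\cE$ be the part of the Dirichlet form coming from the first $N-1$ sites. We claim that every bounded $f=f(G,x)$ satisfies
\begin{align}
\bbE_0|\partial_Nf|&\le C\sqrt{\bbE\cE(f)},\label{eq:c1}\\
|\bbE_0[f\,(u-P_s^\circ u)]|&\le C\sqrt{B(s)\,\bbE\cE^-(f)},\label{eq:c2}\\
|\bbE_0[f\,(P_s^\circ u-1)]|&\le C\sqrt{B(s)\,\bbE[f^2]/s}.\label{eq:c3}
\end{align}
Site $N$ contributes $e^{-v/2}\bbE_0[(\partial_Nf)^2/\cosh h]$ to $\bbE\cE(f)$, so Cauchy--Schwarz gives \eqref{eq:c1}.
For the other two bounds, note that $1/u$ is bounded in $L^2(g)$, and that by hypercontractivity,
\begin{equation}\label{eq:hyper}
\Big\|\sum_z\lambda_z(u(z)-1)\Big\|_{L^4(g)}\le\Big\|\sum_z\lambda_zw(z)\Big\|_{L^2(g)}
\end{equation}
for any coefficients $\lambda_z$ not depending on $g$.
The left side of \eqref{eq:c2} equals $|\bbE_0\cE^\circ(f,\int_0^sP_t^\circ(u-1)dt)|$.
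Moreover $\bbE\cE^-(f)$ is at least the form obtained from $\bbE_0\cE^\circ(f)$ by weighting each edge $\{z,z'\}$ with $\min(u(z),u(z'))$.
Cauchy--Schwarz with these weights, followed by \eqref{eq:hyper} on each edge, gives \eqref{eq:c2}, because $\bbE_0\cE^\circ(\int_0^sP_t^\circ w\,dt)\le B(s)$ by the spectral theorem.
In the same way \eqref{eq:c3} follows from $\bbE[f^2]=\bbE_0[uf^2]$ and $\bbE_0(P_s^\circ w)^2\le B(s)/s$.

Let $\bar r(t)$ be the limsup in $N$ of the supremum of $r(t)$ over inverse temperatures at most $\bar\beta$.
We first show that $\bar r(\infty)=0$.
Fix $s$, and put $\bar\psi=P_s^\circ\psi(z)$ and $\tilde u=e^{\sigma\la g,\bar\psi\ra-|\bar\psi|^2/2}$.
If $z',z''$ are independent samples from $P_s^\circ(z,\cdot)$, then
\[
\bbE_0(P_s^\circ u-\tilde u)^2=\bbE\big[e^{\la\psi(z'),\psi(z'')\ra}-2e^{\la\psi(z'),\bar\psi\ra}+e^{|\bar\psi|^2}\big]=o(1).
\]
Indeed, by reversibility and Lemma~\ref{lem:conc} the first exponent concentrates at $p\beta^2r^\circ(2s)^{p-1}$, and the other two are conditional expectations of it.
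Now take $f=P_tx_N$, so that $|f|\le1$ and $\cE(f)\le1/t$, and let $\bar f$ be its average over $\sigma$.
By \eqref{eq:c2} applied to $2\sigma f-f^2$, and then \eqref{eq:c1},
\[
r(t)\le2r(t)-r(2t)=\bbE_0[(2\sigma f-f^2)u]\le\bbE_0[(2\sigma\bar f-\bar f^2)\tilde u]+C_st^{-1/4}+o(1).
\]
Averaging over $\sigma$ and maximizing pointwise in $\bar f$ bounds the last expectation by
\[
\bbE_0\bigg[e^{-|\bar\psi|^2/2}\,\frac{\sinh^2\la g,\bar\psi\ra}{\cosh\la g,\bar\psi\ra}\bigg]=\bbE\,\sm(|\bar\psi|^2).
\]
The function $\sm$ is continuous and increasing.
Sending $N$, $t$ and $s$ to infinity in this order gives $\bar r(\infty)\le\sm(p\bar\beta^2\bar r(\infty)^{p-1})$. So $\bar r(\infty)=0$ by \eqref{eq:betad}.

Next take $f=\int_0^sP_tx_N\,dt$ and $A=\int_0^sr(t)dt=\bbE_0[\sigma fu]$.
Then $\bbE\cE(f)\le A$ and $\bbE[f^2]\le sA$.
Writing $u=1+(u-P_s^\circ u)+(P_s^\circ u-1)$ and using \eqref{eq:c1}--\eqref{eq:c3} gives $A\le C\sqrt{A(1+B(s))}$. Thus for any $\ell>0$,
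\[
\int_0^sr(t)\,dt\le C\Big(1+\ell+r^\circ(\ell)\int_0^sr^\circ(t)\,dt\Big)+o(1).
\]
Choose $\ell$ with $C\bar r(\ell)\le1/2$. After taking the supremum over inverse temperatures and the limsup in $N$, the integral on the right is absorbed into the left side.
\end{proof}

\subsection{Static estimates}

Write $\hat x=x/\sqrt N$.

\begin{definition}
A finite measure $\omega$ on $\Sigma_N$ is \textbf{$(\theta,\eps)$-diffuse} if $\omega(|\Pi\hat x|^2>\theta)\le\eps$ for every orthogonal projection $\Pi$ of rank at most $\sqrt N$. We also set
\[
M(\omega)=\int\hat x\hat x^\top d\omega,\qquad Q(\omega)=\sup_{\|A\|_F\le1}\int\la\hat x,A\hat x\ra^2d\omega.
\]
\end{definition}

If $\omega$ has mass $m$ and is $(\theta,\eps)$-diffuse with $\theta\ge N^{-1/5}$, then
\begin{equation}\label{eq:Q}
\|M(\omega)\|_{\op}\le m\theta+\eps,\qquad Q(\omega)\le2\theta\|M(\omega)\|_{\op}+2mN^{-1/2}+\eps.
\end{equation}
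For the second bound, take $A$ symmetric and let $\Pi$ project onto the eigenvectors of its $\lfloor\sqrt N\rfloor$ eigenvalues of largest modulus. Then $|\la\hat x,A\hat x\ra|\le|A\hat x||\Pi\hat x|+N^{-1/4}$.
If $m=1$, then $\omega^{\otimes2}(R^2)=\|M(\omega)\|_F^2\le Q(\omega)$, and so
\begin{equation}\label{eq:R3}
\omega^{\otimes2}(R^2)\le4\theta^2+3\eps,\qquad\omega^{\otimes2}(|R|^3)\le\sqrt\theta\,\omega^{\otimes2}(R^2)+\eps.
\end{equation}

\begin{lemma}\label{lem:diffuse}
There is $a>0$ such that $\bbE\log\mu^{\otimes2}(e^{aNR^2})\le C$, and such that w.o.p.\ $\mu$ is $(\theta,e^{-a\theta N})$-diffuse for all $\theta\ge4N^{-1/5}$.
\end{lemma}

\begin{proof}
We first show that for each $\eta>0$,
\begin{equation}\label{eq:overlap}
\bbE\mu^{\otimes2}(|R|\ge\eta)\le e^{-c(\eta)N}.
\end{equation}
In the planted model at $\bar\beta$, Lemmas~\ref{lem:conc} and~\ref{lem:auto} show that the static overlap tends to zero.
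By \eqref{eq:contig}, its disorder has relative entropy $o(N)$ with respect to $\gamma$.
The function $\log\hat Z$, still defined at $\beta$, is $C\sqrt N$-Lipschitz with nonpositive mean under $\gamma$.
So its mean in the planted model at $\bar\beta$ is at most $o(N)$.
Let $\hat Z_q$ be the part of $\hat Z$ coming from $\{R(X_0,\cdot)=q\}$.
Raising the planted strength from $\beta$ to $\bar\beta$ multiplies $\hat Z_q$ by $e^{\beta(\bar\beta-\beta)Nq^p+O(1)}$.
Hence $\bbE\log\hat Z_q\le-cN|q|^p+o(N)$ for $q\ge0$.
The same follows for $q<0$, since the centered part of $H$ is invariant in law under $x\mapsto-x$.
Gaussian concentration and $\bbE[1/\hat Z]=1$ now give \eqref{eq:overlap}.

For a deterministic function $F$ of $j$ replicas, direct integration gives
\begin{equation}\label{eq:replica}
\bbE\big[\hat Z^{j-1}\mu^{\otimes j}(F)\big]=2^{-jN}\sum_{x^{(1)},\dots,x^{(j)}}Fe^{\Phi},
\qquad\Phi=\sum_{l<l'}\la\phi(x^{(l)}),\phi(x^{(l')})\ra.
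\end{equation}
Split $\mu^{\otimes2}(e^{aNR^2})=Y_1/\hat Z+Y_2$ according to whether $|R|\le\eta$.
For small $\eta$ and then small $a$, we have $\bbE Y_1\le C$ by \eqref{eq:phi} and \eqref{eq:replica}, and $\bbE Y_2\le1$ by \eqref{eq:overlap}.
The first claim follows from Jensen's inequality applied to $\log(1+1/\hat Z)+\log(1+Y_1+Y_2)$.

Next, let $A_j$ be the set of $j$-tuples with $|\sum_lx^{(l)}|^2\ge16jN$ and $\Phi\le N$.
By a Chernoff bound, its uniform measure is at most $2^{N/2}e^{-4N}$.
Since w.o.p.\ $\hat Z\ge e^{-\sqrt N}$, \eqref{eq:replica} shows that w.o.p.
\begin{equation}\label{eq:Aj}
\mu^{\otimes j}(A_j)\le e^{-N}\qquad\text{for all }j\le17N^{1/5}.
\end{equation}
Call $\{x:\la\hat x,v\ra\ge\sqrt\theta\}$ a $\theta$-cap if $|v|=1$.
We claim that for small $a'<1/20$, w.o.p.\ every $\theta$-cap with $\theta\ge N^{-1/5}$ has mass at most $e^{-a'\theta N}$.
This implies the lemma, since by a net argument $\{|\Pi\hat x|^2>4\theta\}$ is covered by $5^{\sqrt N}$ such caps.

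Two independent samples from any probability measure on a $\theta$-cap have mean overlap at least $\theta$.
So \eqref{eq:overlap} proves the claim for $\theta\ge\theta_0$, given any $\theta_0>0$, if $a'$ is small depending on $\theta_0$.
Suppose the claim fails. Choose a violating $\theta$-cap $B$ with $\theta$ more than half the supremum of all violating values, and let $\omega=\mu(\cdot\mid B)$.
Then $\theta<\theta_0$, and every $2\theta$-cap has $\omega$-mass at most $e^{-a'\theta N}$.
So $\omega$ is $(8\theta,\eps)$-diffuse with $\eps$ negligible.
Let $j=\lceil16/\theta\rceil$. By \eqref{eq:phi} and \eqref{eq:R3}, $\omega^{\otimes j}(|\Phi|)\le Cj^2N\theta^{5/2}\le N/2$ if $\theta_0$ is small. Here $C$ does not depend on $a'$.
Every tuple in $B^j$ has $|\sum_lx^{(l)}|^2\ge j^2\theta N\ge16jN$.
Therefore $\mu^{\otimes j}(A_j)\ge\frac12\mu(B)^j\ge\frac12e^{-17a'N}$, contradicting \eqref{eq:Aj}.
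\end{proof}

\subsection{The log-Sobolev inequality in the disorder}

The following proposition bounds the information left at time $T$ by the information lost before $T$. Set
\[
D(s)=I(T-s)-I(T),\qquad
\err(T)=\sqrt{\delta(T/2)}\,\min\big\{\delta(T/2)^2,\ I(T/2)+1/N\big\}.
\]

\begin{proposition}\label{prop:main}
There is a constant $C$ such that for every fixed $T_0$ and all large $N$, we have $I(T)\le C(|I'(T)|+\Xi)$ in each of the following cases.
\begin{enumerate}
\item[(a)] $3\le T\le T_0$ and $\Xi=D(2T/3)+1/T$.
\item[(b)] $2\le2\ell\le T\le T_0$ and $\Xi=D(\ell)+\delta(\ell)D(T/2)+\err(T)$.
\item[(c)] $2\le T\le\log^2N$ and $\Xi=D(1)+\sum_ss^2\delta(s)^2D(2s\wedge\frac T2)+\err(T)$, where the sum is over $s\in\{1,2,4,\dots\}$ with $s<T/2$.
\end{enumerate}
\end{proposition}

\begin{proof}
Write $(x,y)=(X_0,X_T)$, and let $\bbE^{x,y}$ denote expectation given $(G,x,y)$. For $f>0$ define
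\[
a_i[f]=\frac{\sA_i(x_if)}{\sA_if}-\tanh h_i=\frac{\sech^2(h_i)\,\partial_if}{\sA_if}\in[-2,2].
\]
This is the change in the conditional mean of spin $i$ when $\mu$ is tilted by $f$.
By Pinsker's inequality, $(\sA_if)a_i[f]^2$ is at most twice the conditional entropy of $f$, and hence at most twice the conditional covariance of $f$ and $\log f$.
These covariances sum to the entropy production, so
\begin{equation}\label{eq:production}
\bbE\sum_i\mu\big(f\,a_i[f]^2\big)\le2N|I'(t)|\qquad\text{for }f=k_t(X_0,\cdot).
\end{equation}

\smallskip\noindent\textbf{Step 1: comparison with two independent planted points.}
Under $\bbQ$, let $x,y$ be independent and uniform, and let $G-\phi(x)-\phi(y)$ be standard Gaussian.
On triples $(G,x,y)$ we have $d\bbP/d\bbQ=k_T(x,y)e^{\la\phi(x),\phi(y)\ra}/\hat Z$. Thus
\[
NI(T)=K_1+K_2-\bbE\la\phi(x),\phi(y)\ra+\bbE\log\hat Z,
\]
where $K_1$ is the relative entropy between the two laws of $(x,y)$, and $K_2$ is the expected relative entropy between the two conditional laws of $G$.
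By the log-Sobolev inequality,
\[
K_2\le\tfrac12\bbE|\nabla_G\log\rho|^2,\qquad\rho=e^{-H(y)}P_T(x,y).
\]
By tensorization of entropy, $K_1\le\sum_i\bbE b_i^2$ with $b_i=\bbE[y_i\mid x,y_{-i}]$.
Under $\bbQ$ given $(x,y)$, the field $h_i(y)$ is Gaussian with variance $v\le C$ and mean $vy_i+O(R(x,y)^2+1/N)$.
The map $G\mapsto(\tanh h_i(y))_i$ is $C$-Lipschitz, so the transport inequality gives
\[
\bbE[\tanh h_i(y)\mid x,y]=\sm(v)y_i+e_i,\qquad\bbE\sum_ie_i^2\le C\big(K_2+N\,\bbE R(x,y)^4+1/N\big).
\]
On the other hand $\bbE[y_i\mid G,x,y_{-i}]=\tanh h_i(y)+a_i[k_T(x,\cdot)](y)$. Hence
\[
(1-\sm(v))\,b_i=\bbE\big[e_i+a_i[k_T(x,\cdot)](y)\ \big|\ x,y_{-i}\big].
\]
Since $\sm(v)\le1-c$, this bounds $K_1$. Using \eqref{eq:phi}, \eqref{eq:contig} and \eqref{eq:production}, we conclude that
\begin{equation}\label{eq:step1}
I(T)\le C\Big(|I'(T)|+\tfrac1N\bbE|\nabla_G\log\rho|^2+\bbE|R(x,y)|^3+\bbE\mu^{\otimes2}(|R|^3)+N^{-3/2}\Big).
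\end{equation}

\smallskip\noindent\textbf{Step 2: the gradient.}
For any $\tau\in(0,T)$, reversibility gives $\rho=\sum_zP_\tau(x,z)P_{T-\tau}(y,z)e^{-H(z)}$. Differentiating the three factors,
\begin{equation}\label{eq:gradient}
\nabla_G\log\rho=\cS_{[0,\tau]}(x,y)+\cS_{[0,T-\tau]}(y,x)-\bbE^{x,y}\phi(X_\tau),
\end{equation}
where $\cS$ is computed as follows.
Moving $G$ in a direction $\mathbf v$ moves $H$ in the direction $V=\la\mathbf v,\phi\ra$, and the generator has derivative $\dot\cL f=\sum_i(\sA_if)\,a_i[f]\,\partial_iV$.
With $f_t=k_{T-t}(\cdot,y)$, Duhamel's formula gives \eqref{eq:gradient} with
\[
\la\cS_J(x,y),\mathbf v\ra
=\frac{1}{k_T(x,y)}\int_JP_t\dot\cL f_t(x)\,dt
=\bbE^{x,y}\sum_{(t,i):\,t\in J}a_i[f_t](X_t)\,\partial_iV(X_t).
\]
The last sum is over updates, of site $i$ at time $t$, including those that leave the spin unchanged.
The second equality is the compensation formula for the Poisson clocks. Note that the summand does not depend on spin $i$.
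By reversibility, $\cS_J(y,x)$ and $\cS_J(x,y)$ have the same law.

Let $n_{t,i}\ge1$ be the rank of the update $(t,i)$ among the updates of site $i$ in $[\lfloor t\rfloor,t]$. For $J=[s,s']$ set
\[
W_J=\bbE^{x,y}\sum_{(t,i):\,t\in J}n_{t,i}^2\,a_i[f_t](X_t)^2,
\qquad
\omega_i=\bbE^{x,y}\sum_{t\in J:\ (t,i)\text{ is an update}}n_{t,i}^{-2}\,\mathbf 1\{X_t\in\cdot\}.
\]
Each $\omega_i$ has mass at most $2(s'+1)$.
In the stationary chain, $X_t$ is independent of the clocks before time $t$.
So the compensation formula and \eqref{eq:production} give $\bbE W_J\le CND(s')$.
Also $\bbE W_J^2\le N^C$.

We can write $\partial_iV(z)=\la\mathbf v_i,\hat z^{\otimes(p-1)}\ra$ with $\sum_i|\mathbf v_i|^2\le C|\mathbf v|^2$.
Since $p\ge3$, Cauchy--Schwarz in all but two indices gives $(\partial_iV(z))^2\le\sum_l\la\hat z,A_{i,l}\hat z\ra^2$ for matrices with $\sum_l\|A_{i,l}\|_F^2=|\mathbf v_i|^2$.
Another application of Cauchy--Schwarz yields
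\begin{equation}\label{eq:score}
|\cS_J|^2\le C\,W_J\max_iQ(\omega_i).
\end{equation}

\smallskip\noindent\textbf{Step 3: bounds on $Q(\omega_i)$.}
Below, $\eps$ denotes functions of $(G,x,y)$ with values in $[0,CT]$ and negligible mean, not depending on $i$. Then $\bbE[\eps W_J]$ is negligible.
W.o.p.\ each interval of a grid of mesh $1/N$ in $[0,T]$ contains at most $N^{1/10}$ updates. This extends the estimates below from grid times to all times.

Let $s\le t\le T/2$. Given $(G,x,y)$, the law of $X_t$ has density $k_t(x,\cdot)k_{T-t}(\cdot,y)/k_T(x,y)$ with respect to $\mu$.
By Lemma~\ref{lem:conc} and $\bbE[1/k_T(x,y)]\le1$, this density evaluated at $X_t$ is w.o.p.\ at most $e^{3N\delta(s)}$.
Lemma~\ref{lem:diffuse} then shows that w.o.p.\ $|\Pi\hat X_t|^2\le C\delta(s)$ for all $t\in[s,T/2]$.
The failure probability is uniform over projections $\Pi=\Pi(G,x,y)$ of rank at most $\sqrt N$.
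Taking the worst such $\Pi$, we see that if $s'\le T/2$ then every $\omega_i$ is $(C\delta(s),\eps)$-diffuse. By \eqref{eq:Q},
\begin{equation}\label{eq:Q1}
Q(\omega_i)\le C(s'+1)\delta(s)^2+\eps\qquad(s'\le T/2).
\end{equation}

When $T\le T_0$ we can remove the factor $s'+1$.
By Lemma~\ref{lem:conc}, w.o.p.\ $|R(X_t,X_{t'})|\le r(|t-t'|)+o(1)$ for all $t,t'\le T$.
The matrix $\sum_tn_{t,i}^{-2}\hat X_t\hat X_t^\top$ has the same nonzero eigenvalues as $(R(X_t,X_{t'})n_{t',i}^{-2})_{t,t'}$.
The absolute row sums of the latter are at most $C\sum_{j=0}^{\lceil T\rceil}r(j)+o(1)$, which is bounded independently of $T_0$ by Lemma~\ref{lem:auto}.
So $\|M(\omega_i)\|_{\op}\le C+\eps$. Since every measure is $(1,0)$-diffuse, \eqref{eq:Q} gives
\begin{equation}\label{eq:Q2}
Q(\omega_i)\le C+\eps\quad\text{for all }J,\qquad Q(\omega_i)\le C\delta(s)+\eps\quad\text{if }s'\le T/2.
\end{equation}

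\smallskip\noindent\textbf{Step 4: conclusion.}
For (a), average \eqref{eq:gradient} over $\tau\in[T/3,2T/3]$.
By \eqref{eq:score} and \eqref{eq:Q2}, the $\cS$ terms have second moment at most $CND(2T/3)+o(1)$.
By Lemmas~\ref{lem:conc} and~\ref{lem:auto}, $\bbE|\frac3T\int_{T/3}^{2T/3}\phi(X_\tau)d\tau|^2\le CN/T$, and both overlap terms in \eqref{eq:step1} are at most $C/T$.

For (b) and (c), take $\tau=T/2$.
In (b), split $[0,T/2]$ at $\ell$ and use \eqref{eq:score} and \eqref{eq:Q2}.
In (c), split it at the powers of two, use \eqref{eq:Q1}, and sum the pieces by Cauchy--Schwarz with weights $1/s$.
This gives the terms involving $D$, up to negligible errors.

By \eqref{eq:phi}, the remaining terms in \eqref{eq:step1} are at most $C(\bbE\pi^{\otimes2}(|R|^3)+N^{-3/2})$ for three random measures $\pi$.
These are the law of $X_{T/2}$ given $(G,x,y)$, the measure $P_{T/2}(X_{T/2},\cdot)$ from which $x$ and $y$ are conditionally independent samples, and $\mu$ itself.
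As in Step 3, each is $(C\delta(T/2),\eps')$-diffuse with $\bbE\eps'$ negligible.
Each also has $\bbE\KL(\pi|\mu)\le2NI(T/2)$.
The entropy inequality and Lemma~\ref{lem:diffuse} therefore give $\bbE\pi^{\otimes2}(R^2)\le C(I(T/2)+1/N)$.
Now \eqref{eq:R3} gives $\bbE\pi^{\otimes2}(|R|^3)\le C\,\err(T)$.
All smaller errors are absorbed because $\err(T)\ge N^{-11/10}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fast}]
Integrating case (a) against $dT/T$ over $[3,\ell]$ gives $I(\ell)\le C/\log(\ell/3)$ for each fixed $\ell>3$ and large $N$.
We improve this three times by comparison with a smooth decreasing function $\bar I$.
If $I(0)<\bar I(0)$ and $T$ is the first time at which $I=\bar I$, then
\[
|I'(T)|\le|\bar I'(T)|,\qquad D(s)\le\bar I(T-s)-\bar I(T).
\]
Each time, we insert these bounds into Proposition~\ref{prop:main}, divide by $\bar I(T)$, and reach a contradiction.

First fix a small $\eta>0$, and $\ell$ with $\delta(\ell)\le\eta$ for large $N$.
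Take $\bar I(t)=A(1+t)^{-2}$ with $A=(1+\ell/\eta)^2$, so that $T\ge\ell/\eta$.
If $T\le T_0$, case (b) gives $1\le C(\ell/T+\eta+\sqrt\eta)$, which is false.
Thus $I(t)<A(1+t)^{-2}$ on any fixed interval once $N$ is large, and $A$ does not depend on the interval.

Second, take $\bar I(t)=2A(1+t)^{-2}e^{-\alpha t}$ with $\alpha>0$ small. By the previous step, $T\ge(\log2)/\alpha$.
Suppose $T\le t_1$. On $[0,T]$ we have $\bar I\ge N^{-1/5}$, and hence $\delta\le2\bar I$.
For $s\le T/2$ we have $D(s)\le C\alpha se^{\alpha s}\bar I(T)$.
So the sum in case (c) is at most
\[
C\sum_ss^2\cdot A^2s^{-4}e^{-2\alpha s}\cdot\alpha se^{2\alpha s}\,\bar I(T)\le CA^2\alpha\,\bar I(T).
\]
Also $\err(T)\le C\bar I(T/2)^2\le CAT^{-2}\bar I(T)$. Hence $1\le CA^2\alpha$, which is false for small $\alpha$. We conclude that
\begin{equation}\label{eq:expdecay}
\delta(t)\le4A(1+t)^{-2}e^{-\alpha t}\quad(t\le t_1),\qquad\delta(t)\le N^{-\alpha c_1}\quad(t\ge t_1).
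\end{equation}

Third, take $\bar I(t)=(1+t/\log N)^{-\lambda\log N}\ge e^{-\lambda t}$ with $\lambda\in(0,\alpha)$ small.
Define $T_*=O(\log N)$ by $\bar I(T_*)=N^{-1-\lambda}$.
By \eqref{eq:expdecay} and $I\le\log2$, we have $T\ge2t_1$. Suppose $T\le T_*$. Then
\[
|\bar I'(T)|\le\lambda\bar I(T),\qquad D(s)\le\lambda se^{\lambda s}\bar I(T),\qquad\bar I(T/2)+1/N\le2N^\lambda\bar I(T).
\]
In case (c), use the second bound for the terms with $s\le t_1$. Use the third for the remaining terms and for $\err(T)$.
With \eqref{eq:expdecay}, this gives
\[
1\le C\big(A^2\lambda+T^2N^{\lambda-2\alpha c_1}+N^{\lambda-\alpha c_1/2}\big),
\]
which is false for small $\lambda$ and large $N$. Therefore $NI(T_*)\le N^{-\lambda}$.

By Pinsker's inequality, this proves the upper bound in the planted model.
For the lower bound, let $t\le\min(c_1,1/20)\log N$.
Then w.o.p.\ $R(X_0,X_t)\ge N^{-1/20}/2$, by Lemma~\ref{lem:conc} and $r(t)\ge e^{-t}$.
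By Lemma~\ref{lem:diffuse}, the set of such points has negligible Gibbs mass.
Finally, \eqref{eq:contig}, \eqref{eq:R3} and Lemma~\ref{lem:diffuse} give $\bbE\log\hat Z\le CN^{-1/10}$.
So the planted and original laws of $G$ are within $CN^{-1/20}$ in total variation, and both bounds transfer to the original model.
\end{proof}

\begin{remark}
We have not shown that Theorem~\ref{thm:fast} holds from a uniform initialization, nor that Theorem~\ref{thm:slow} holds for small $p$ or down to $\beta_d$ exactly.
Neither proof applies to the SK model.
The first needs barriers of height proportional to $N$ around typical configurations.
The second needs $p\ge3$ in \eqref{eq:phi}, Lemma~\ref{lem:auto} and \eqref{eq:score}.
\end{remark}

\end{document}
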